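\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ddc}{dd^c}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\oS}{\overline S}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2.}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}

\title{Viehweg hyperbolicity and isotriviality in K\"ahler families}
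\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth proper families of compact K\"ahler manifolds, possibly
carrying a klt boundary with relative simple normal crossings, over the
complement of a normal crossing divisor. The family need only be
holomorphic, and K\"ahler locally over the base. When the fibers have
good minimal models, we prove that maximal variation forces the base to
be of log general type. This is Viehweg's hyperbolicity conjecture for
K\"ahler families. Applying the recent abundance theorem to a
quasi-projective base, we also show that the family is bimeromorphically
constant along a fibration which is constant or of general type. The
conjectures of Campana and of Kebekus--Kov\'acs follow for K\"ahler
families. No compactification of the total space is assumed.
\end{abstract}

\maketitle

\section{Introduction}

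Let $\oS$ be a compact K\"ahler manifold, $D$ a simple normal crossing
(SNC) divisor on it, and $S=\oS\setminus D$. The logarithmic Kodaira
dimension
\[
 \bar\kappa(S)=\kappa(\oS,K_{\oS}+D)
\]
is expected to limit the variation of any smooth family of non-uniruled
manifolds over $S$. Viehweg conjectured that $\bar\kappa(S)=\dim S$ when
the variation is maximal. Kebekus and Kov\'acs \cite{KK} conjectured that
the variation is at most $\bar\kappa(S)$ whenever $\bar\kappa(S)\ge0$.
Campana \cite{Cam11} conjectured that there is no variation at all when
$S$ is special. All three statements were first made for canonically
polarized fibers. This paper concerns their analogues for families of
K\"ahler manifolds.

For algebraic families, Viehweg--Zuo \cite{VZ} constructed big subsheaves
of symmetric logarithmic differentials on the base, and
Campana--P\u aun \cite{CP} deduced Viehweg's conjecture. Popa--Schnell
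\cite{PS} extended it to fibers with good minimal models. Building on
Jabbusch--Kebekus \cite{JK}, Taji proved the other two conjectures, first
for canonically polarized fibers \cite{Taji16} and then for fibers with
good minimal models \cite{Taji}. For pairs, Wei--Wu treated fibers of log
general type \cite{WW,WW2}, and Deng proved Viehweg's conjecture for klt
Calabi--Yau fibers \cite{DengCY}. Casalaina-Martin--Zhjeqi recently
obtained versions over Deligne--Mumford stacks \cite{CZ1,CZ2}. These works
concern projective morphisms. They depend on a compactification of the
total space and on the bigness of determinants of pluricanonical direct
images, as in Kawamata's theorem \cite{Kaw}.

For K\"ahler families even the invariance of plurigenera is recent. It is
due to Li--P\u aun--Wang--Zhou \cite{LPWZ}, and to Liu--Wan \cite{LW} for
klt pairs. Their idea is to perturb the log canonical class by a small
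K\"ahler class. The perturbed class has twisted K\"ahler--Einstein
metrics that vary positively, and, by the minimal model program of
Hacon--Xie \cite{HX}, it has relative models. We use both outcomes of this
perturbation to study the base of the family.

By a \emph{family} $f\colon(\X,B)\to S$ over a connected complex manifold
we shall mean the following data. The map $f$ is a proper holomorphic
submersion with connected fibers $X_x$ of dimension $n\ge1$. The rational
divisor $B$ has coefficients in $[0,1)$ and relative simple normal
crossings. Every point of $S$ has a neighborhood whose inverse image is
K\"ahler. Two fibers are \emph{equivalent} if there is a bimeromorphic map
between them that identifies the spaces of forms
$H^0(X_x,k(K_{X_x}+B_x))$ for all sufficiently divisible $k$. For $B=0$
this just means that they are bimeromorphic. The family has \emph{maximal
variation} if a very general point of $S$ lies on no nonconstant
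holomorphic disk over which all fibers are equivalent. This holds if a
very general fiber is equivalent to only countably many others.

An SNC pair $(X,B)$ on a compact K\"ahler manifold has a \emph{good
Zariski decomposition} if, on some modification $p\colon W\to X$ with $W$
a K\"ahler manifold,
\begin{equation}\label{eq:zariski}
 p^*(K_X+B)\sim_\Q P+F,
\end{equation}
where $P$ is semiample and $F$ is the divisorial negative part
\cite{Bou04} of the left-hand side. A pair with a good minimal model has
such a decomposition.

\begin{theorem}\label{thm:viehweg}
Let $f\colon(\X,B)\to S=\oS\setminus D$ be a family whose fibers have good
Zariski decompositions. If $f$ has maximal variation, then $\oS$ is
projective and $K_{\oS}+D$ is big.
\end{theorem}

Theorem~\ref{thm:viehweg} extends the theorem of Popa--Schnell to
K\"ahler fibers. The family need not extend over $D$, and it need not
carry a monodromy-invariant K\"ahler class. For pairs of intermediate
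Kodaira dimension the statement appears to be new even for algebraic
families.

Our second result concerns arbitrary variation. Let $\oS$ be projective,
and let $g\colon\oS\dashrightarrow M$ be a fibration, that is, a dominant
rational map with irreducible general fiber. On a model where $g$ is a
morphism of projective manifolds, and $D$ is replaced by its reduced
inverse image, the \emph{orbifold base} is given by
\[
 \Delta_g=\sum_Q\Bigl(1-\frac1{m_Q}\Bigr)Q .
\]
Here $m_Q$ is the least multiplicity in $g^*Q$ of a component that
dominates the prime divisor $Q$ and is not contained in $D$, and
$m_Q=\infty$ if there is no such component. The fibration is of
\emph{general type} if $\dim M>0$ and $K_M+\Delta_g$ is big on every
model. It suffices to test models with $\Delta_g$ SNC, since these
dominate all others. The base $S$ is \emph{special} if it has no fibration
of general type \cite{Cam04,Cam11}. We call $f$ \emph{isotrivial along}
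$g$ if the fibers of $f$ over a very general fiber of $g$ are all
equivalent.

We shall need the following form of abundance.

\smallskip
\noindent\textbf{(Z)} \emph{Every compact K\"ahler SNC pair with rational
coefficients in $[0,1]$ and pseudoeffective log canonical class has a good
Zariski decomposition.}
\smallskip

\noindent
This is proved in the recent preprint \cite[Theorem~2.13]{OAI}, using
OpenAI's theorem on logarithmic Iitaka subadditivity; we follow the
formulation in \cite{HL}. We record where it is used. It plays no role in
Theorem~\ref{thm:viehweg}.

\begin{theorem}\label{thm:campana}
Let $\oS$ be projective, and let $f\colon(\X,B)\to S$ be a family whose
fibers have good Zariski decompositions. Granting \textup{(Z)} for
projective pairs of dimension at most $\dim S$, the following hold.
\begin{enumerate}
\item The family is isotrivial along a fibration which is either constant
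or of general type.
\item If $S$ is special, then all fibers of $f$ are equivalent.
\item If $\bar\kappa(S)\ge0$, then $f$ is isotrivial along the Iitaka
fibration of $K_{\oS}+D$.
\end{enumerate}
\end{theorem}

Parts (2) and (3) are the conjectures of Campana and Kebekus--Kov\'acs for
K\"ahler families. For algebraic families with $B=0$ they are Taji's
theorems, which do not require (Z). If $\dim S\le3$, the required case of
(Z) is classical. Applying (Z) to the fibers as well reduces the
hypothesis on them to pseudoeffectivity
(Corollary~\ref{cor:psef}).

\subsection*{Strategy of the proof}
By the K\"ahler--Einstein construction of \cite{LW}, the log
$m$-canonical forms on the fibers make up a vector bundle $E$ on all of
$S$. It carries the continuous pseudonorm $N(s)=\int|s|^{2/m}$. In
Section~\ref{sec:norms} we recall this, and we sharpen the extension of
sections by minimizing the mass of the metric used to extend them.

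In Section~\ref{sec:covers} we derive from $N$ two positively curved
metrics on $\det E$, with curvatures $\Theta$ and $\Theta'$. The first is
the Hodge metric of a cyclic cover of a fiber power of $\X$. The second is
the Monge--Amp\`ere energy of $\log N$. The ratio of the two metrics is
bounded by a constant depending only on $m$ and the rank of $E$. This
bound is what replaces a compactification of $\X$.

The form $\Theta'$ detects variation. Where it vanishes, we find in
Section~\ref{sec:flat} a frame of constant norm and a meromorphic vector
field preserving that frame. The relative model of the perturbed class
contracts the poles of the vector field, so its flow identifies the
fibers. This takes the place of Kawamata's theorem.

The form $\Theta$ is controlled by the base. In Section~\ref{sec:base} an
Ahlfors estimate bounds it near $D$, and the theorem of Campana--P\u aun
bounds its class by the log canonical class of an orbifold base. We
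combine the two sides in Section~\ref{sec:proofs}.
Section~\ref{sec:variants} contains an application and comments on the
hypotheses.

\section{Pluricanonical norms and perturbed models}\label{sec:norms}

In this section we collect what we need from \cite{LW}, fix the degree
$m$, and prove an extension statement with a sharp constant.

\subsection{Conventions}
We write $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, we denote the
unit disk by $\DD$, and we abbreviate plurisubharmonic to psh. A very
general point is one outside a countable union of locally closed, nowhere
dense analytic subsets. We often use that a psh function, locally bounded
above, extends across a nowhere dense analytic subset. In particular, a
bounded psh function on a Zariski open subset of a connected compact
manifold is constant.

\subsection{The perturbed class}
For $mB$ integral put $E_m=f_*\OO_\X(m(K_{\X/S}+B))$.

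\begin{theorem}[Liu--Wan]\label{thm:LW}
Let $f\colon(\X,B)\to S$ be a family.
\begin{enumerate}
\item The sheaf $E_m$ is locally free and commutes with base change
\textup{\cite[Theorem~8.1, Remark~8.2]{LW}}.
\item Over a small disk there is a crepant modification of $(\X,B)$ which
is again a family, has K\"ahler total space and canonical fiber pairs, and
has the same sheaves $E_m$ \textup{\cite[Lemma~4.2]{LW}}.
\item Let $S$ be a disk with coordinate $t$, let $\omega$ be a K\"ahler
form on $\X$, and let the fiber pairs be canonical. Suppose that
$\alpha=c_1(K_{\X/S}+B)+\varepsilon[\omega]$, where $\varepsilon>0$, is
big on $X_{t_0}$. Over a neighborhood of $t_0$ there are a normal space
$\X_\varepsilon$, proper over the base, with a K\"ahler form $\gamma$, and
modifications $\X\xleftarrow{\mu}\mathcal W\xrightarrow{\nu}\X_\varepsilon$
over the base, such that
\[
 \mu^*\alpha=\nu^*[\gamma]+[R],\qquad R\ge0 .
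\]
The divisor $R$ and every $\mu$-exceptional divisor are $\nu$-exceptional.
Outside a discrete set of parameters, $\mathcal W_t$ is smooth and
$\mu_t,\nu_t$ are modifications
\textup{\cite[Proposition~4.5 and its proof]{LW}}.
\end{enumerate}
\end{theorem}

Part (1) is obtained from a positively curved metric on $K_{\X/S}+B$ over
each small disk. That metric is a limit, as $\varepsilon\to0$, of
normalized twisted K\"ahler--Einstein metrics in the classes $\alpha$.

From now on all fibers have good Zariski decompositions, so their log
canonical rings are finitely generated. Call $x\in S$ \emph{adapted} to
$m$ if $\Sym^kE_m\to E_{km}$ is surjective at $x$ for all $k\ge1$. We fix
$m\ge2$ to which some point is adapted, and write $E=E_m$ and
$r=\operatorname{rank}E\ge1$. On any connected submanifold of $S$ through
an adapted point, a very general point is adapted.

\begin{lemma}\label{lem:lelong}
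Let $(X,B)$ be an adapted fiber, and let $\omega$ be a K\"ahler form on
$X$. For all small $\varepsilon>0$, every closed positive current in
$c_1(K_X+B)+\varepsilon[\omega]$ has positive generic Lelong number along
each prime divisor in the base locus of $|m(K_X+B)|$.
\end{lemma}

\begin{proof}
At an adapted point this base locus is the stable base locus. So the
strict transform of such a divisor is a component of $F$ in
\eqref{eq:zariski}. Minimal multiplicities are lower semicontinuous on the
pseudoeffective cone \cite[Proposition~3.5]{Bou04}. Hence the class
$p^*(c_1(K_X+B)+\varepsilon[\omega])$ has positive minimal multiplicity
along the components of $F$ for small $\varepsilon$. It remains to pull
the current back by $p$.
\end{proof}

As $P$ is nef, \eqref{eq:zariski} persists under further modifications
(see \cite[\S2]{HL}). Thus the lemma also applies after
Theorem~\ref{thm:LW}(2).

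\subsection{Extensions of least mass}
An element $s\in E_x$ defines an integrable density $|s|^{2/m}$ on $X_x$,
because the coefficients of $B$ are less than one. Put
\[
 N(s)=\int_{X_x}|s|^{2/m}.
\]
By dominated convergence in SNC charts, $N$ is continuous on the total
space of $E$. It is subadditive on each fiber, since $m\ge2$. For a tuple
$\mathbf s=(s_1,\dots,s_r)$ in $E_x$, unitary invariance gives a constant
$c_{r,m}>0$ with
\begin{equation}\label{eq:tuple}
 N(\mathbf s):=\int_{X_x}\Bigl(\sum_i|s_i|^2\Bigr)^{1/m}
 =c_{r,m}\int_{|c|=1}N\Bigl(\sum_ic_is_i\Bigr)\,dc .
\end{equation}

We use the Ohsawa--Takegoshi theorem with optimal constant
\cite{GZ,Cao,ZZ} in the following form. Let $\X\to\DD$ be a proper
submersion from a K\"ahler manifold, and let $L$ be a line bundle with a
positively curved singular metric. Then an $L^2$ section of $K_{X_0}+L$
extends to $\X$ so that the mean over $\DD$ of its fiberwise squared norm
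is at most its squared norm on $X_0$. The iteration in the next proof is
that of Berndtsson--P\u aun \cite{BP}, applied to a tuple.

\begin{proposition}\label{prop:mass}
Consider a family over a neighborhood of $\overline\DD$ with K\"ahler
total space. Every basis $\mathbf s_0$ of the fiber of $E$ at $0$ extends
to a tuple $\mathbf s$ of sections over $\DD$ such that
\[
 I(\mathbf s):=\frac1\pi\int_\DD N(\mathbf s(t))\,d\lambda(t)
 \le N(\mathbf s_0).
\]
\end{proposition}

\begin{proof}
Theorem~\ref{thm:LW}(1) provides an extension with $I(\mathbf s)<\infty$.
Given any such extension, write $B=\sum_jb_j\{z_j=0\}$ locally, and equip
$L=(m-1)(K_{\X/\DD}+B)+B$ with the psh weight
\[
 \frac{m-1}{m}\log\sum_i|s_i|^2+\sum_jb_j\log|z_j|^2 .
\]
The squared norms of the $s_i$ on $X_0$ add up to $N(\mathbf s_0)$. Extend
each of them by the Ohsawa--Takegoshi theorem. By H\"older's inequality
the new tuple $\mathbf s'$ satisfies
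\[
 I(\mathbf s')\le N(\mathbf s_0)^{1/m}\,I(\mathbf s)^{(m-1)/m}.
\]
Therefore $\inf I\le N(\mathbf s_0)$. In a trivialization of $E$ near
$\overline\DD$, the function $N(\mathbf s)$ is comparable to the
subharmonic function $|\mathbf s|^{2/m}$. So a minimizing sequence is a
normal family, and the infimum is attained by Fatou's lemma.
\end{proof}

\section{Two metrics on the determinant}\label{sec:covers}

In this section we compute the curvature of $N$ by Hodge theory, and we
construct the forms $\Theta$ and $\Theta'$. The cyclic covers and the
comparison map of Lemma~\ref{lem:cover} are those of Viehweg--Zuo
\cite{VZ}.

\subsection{Hodge bundles of cyclic covers}
Consider a family over a manifold $T$ and a nowhere vanishing section $s$
of $E$. Put $\Gamma=\lceil B\rceil$ and $L=K_{\X/T}+\Gamma$. Then $s$ is a
section of $mL$ that vanishes on $\Gamma$. Let $\pi\colon\Y\to\X$ be the
functorial resolution \cite{BM} of the hypersurface $\{y^m=s\}$ in the
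total space of $L$. The manifold $\Y$ may be disconnected. It is K\"ahler
over small open subsets of $T$, and the group of $m$-th roots of unity
acts on it. Over the complement $T^\circ$ of a nowhere dense analytic
subset, $\Y\to T$ is smooth and each fiber $Y_x$ resolves the
corresponding cover of $X_x$. The fibers carry a tautological holomorphic
$n$-form $\Omega$ with $\Omega^m=\pi^*s$. Denote its character by $\chi$.

The primitive middle cohomology of the $Y_x$ is, locally on $T^\circ$, a
polarized variation of Hodge structure. Let $\theta$ be its Higgs field,
and let $\nabla'$ be the $(1,0)$-part of the Chern connection of the Hodge
bundle. The Gauss--Manin derivative in a direction $\xi$ of type $(1,0)$
is $\nabla'_\xi+\theta_\xi$. For a holomorphic section $u$ of the Hodge
bundle along a curve with coordinate $t$, Griffiths' curvature formula
\cite{Gri} gives, where $u\ne0$,
\begin{equation}\label{eq:griffiths}
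 \partial_t\partial_{\bar t}\log\|u\|^2
 =\frac{\|(\nabla'u)^\perp\|^2+\|\theta^*u\|^2-\|\theta u\|^2}{\|u\|^2}.
\end{equation}
Here $\perp$ is the projection orthogonal to $u$. Let $e=[\Omega]$. Then
$\theta^*e=0$, and $\|e\|^2$ is a constant multiple of $N(s)$. Put
\[
 A_k(\xi)=\|\theta_\xi^ke\|^2/\|e\|^2 .
\]
The classes $\theta_\xi^ke$ are primitive for every K\"ahler class on
$\Y$, so their norms are computed by the intersection form. Hence $A_k$
does not depend on the K\"ahler class. It is also unchanged when $s$ is
multiplied by a unit.

\begin{lemma}\label{lem:cover}
\begin{enumerate}
\item For $x\in T^\circ$, every holomorphic $n$-form on $Y_x$ of character
$\chi$ equals $(\sigma/s)\Omega$ for some $\sigma\in E_x$.
\item Every point of $T$ has a neighborhood $U$ such that
$A_k(\xi)\le C|\xi|^{2k}$ on $U\cap T^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
A form as in (1) is $(\sigma/s)\Omega$ for a meromorphic section $\sigma$
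of $m(K_{X_x}+B_x)$. In local frames its squared modulus is
$|\sigma|^2|s|^{2/m-2}\prod_j|z_j|^{-2b_j}$, which is at least
$c|\sigma|^2$. So $\sigma$ is locally square integrable, hence
holomorphic.

For (2), note that the pullback of a logarithmic form has at most simple
poles along $\pi^{-1}(\Gamma)$, where $y$ vanishes. Multiplication by $y$
therefore defines morphisms
\[
 \pi^*\bigl(\Omega^p_\X(\log\Gamma)\otimes L^{-1}\bigr)
 \longrightarrow\Omega^p_\Y .
\]
They respect the filtrations by degree in the base, so they commute with
the connecting homomorphisms. Let $\iota$ be the canonical generator of
$\Omega^n_{\X/T}(\log\Gamma)\otimes L^{-1}$. Let $\kappa(\xi)$ be the
Kodaira--Spencer form obtained from smooth logarithmic lifts of the
coordinate fields of $T$. It follows that $\theta_\xi^ke$ is represented,
up to a constant, by $y\,\pi^*(\kappa(\xi)^k\lrcorner\,\iota)$. This is
the restriction to $Y_x$ of a smooth form on $\Y$, which depends
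polynomially on $\xi$ and is defined also over $T\setminus T^\circ$.
Restriction decreases pointwise norms, and the volume of $Y_x$ is locally
bounded on $T$. The Hodge norm is at most a constant times the $L^2$ norm
of any representative. Since $N(s)$ is continuous and positive, (2)
follows.
\end{proof}

\subsection{The determinant section}
Following Viehweg, we pass to the $r$-fold fiber power of $(\X,B)$ over
$S$. This is again a family, with direct image $E^{\otimes r}$. A local
frame $s_1,\dots,s_r$ of $E$ gives it the nowhere vanishing section
$\det(s_i(x_j))$. Put
\[
 Z(x)=\int_{X_x^r}\bigl|\det(s_i(x_j))\bigr|^{2/m}.
\]
This is the partition function studied by Berman \cite{Berman}. The
function $Z^m$ is the squared norm of $s_1\wedge\dots\wedge s_r$ for a
continuous metric on $\det E$. We set
\[
 \Theta=-\ddc\log Z,
\]
and we write $S^\circ$ for the set $T^\circ$ attached to the determinant
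section. Neither depends on the frame.

\begin{proposition}\label{prop:det}
The current $\Theta$ is positive and does not charge analytic subsets. On
$S^\circ$ it is the real analytic form associated with the Hermitian form
$A_1$ of the determinant section.
\end{proposition}

\begin{proof}
Let $s$ be the determinant section and $x\in S^\circ$. By
Lemma~\ref{lem:cover}(1), $\nabla'_\xi e=[(\sigma/s)\Omega]$ for some
$\sigma\in E_x^{\otimes r}$. A permutation of the factors sends $s$ to
$\pm s$. It therefore lifts to $\Y$, and the lift multiplies $e$ by a
constant and commutes with $\nabla'$. Thus the function $\sigma/s$ is
invariant under permutations. So $\sigma$ is an alternating tensor, hence
a multiple of $s$. This shows that $(\nabla'e)^\perp=0$, and
\eqref{eq:griffiths} gives the formula on $S^\circ$. The other assertions
follow from the continuity of $\log Z$.
\end{proof}

\subsection{The energy of the norm}
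Choose a local frame of $E$, with fiber coordinates $c\in\CC^r$. Then
$\varphi=m\log N-\log|c|^2$ is a continuous function on the bundle
$q\colon\PP(E)\to S$ of lines. Put $\varpi=\omega_{\rm FS}+\ddc\varphi$,
so that $\varpi$ is induced by $m\,\ddc\log N$.

We apply the cyclic cover construction to the base $T=E\setminus\{0\}$ and
its tautological section. Along a fiber $E_x$ the form $\Omega=s^{1/m}$ is
the restriction of a holomorphic form on the total space, whose
differential is $\sum_idc_i\wedge\frac{s_i}{ms}\Omega$. For a vertical
vector $\sigma\in E_x$ we therefore have
\[
 \nabla'_\sigma e=\tfrac1m[(\sigma/s)\Omega],\qquad \theta_\sigma e=0 .
\]
By Lemma~\ref{lem:cover}(1), these vertical derivatives form the whole
$\chi$-part of $H^{n,0}$, which has dimension $r$. So
\eqref{eq:griffiths} gives, on the image $\PP(E)^\circ$ of $T^\circ$,
\begin{equation}\label{eq:levi}
 \varpi=b-ma .
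\end{equation}
Here $b$ is semipositive of rank $r-1$ and positive on the fibers of $q$.
The form $a$ is associated with $A_1$; it is semipositive and annihilates
vertical vectors. By Lemma~\ref{lem:cover}(2), $a$ is locally bounded by
the pullback of a K\"ahler form on $S$. Thus $\varphi$ is quasi-psh, and
its restrictions to the fibers are $\omega_{\rm FS}$-psh. The
Bedford--Taylor products \cite{BT} below are therefore defined, and they
do not charge analytic subsets. Put
\[
 \mathcal E(x)=\sum_{j=0}^{r-1}\int_{\PP(E_x)}
 \varphi\,\varpi^j\wedge\omega_{\rm FS}^{r-1-j},
 \qquad
 \Theta'=-\tfrac1m\ddc\mathcal E .
\]
This is the Monge--Amp\`ere energy, which is continuous and increasing in
$\varphi$. It satisfies the cocycle identity, and it equals $\log\det H$
when $N^m$ is replaced by a Hermitian form $H$. Hence $\mathcal E$ and
$m\log Z$ change in the same way under a change of frame. For smooth
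Finsler metrics, $\Theta'$ corresponds to the first Chern form of
\cite{FLW}. The functions $N$, $Z$ and $\mathcal E$ commute with base
change.

We call a family \emph{flat} if $\log N$ is psh on $E\setminus\{0\}$.

\begin{proposition}\label{prop:energy}
\begin{enumerate}
\item The function $w=\log Z-\frac1m\mathcal E$ is bounded on $S$, and
$\Theta'=\Theta+\ddc w$.
\item We have $\Theta'\ge0$. If $\Theta'=0$, then the family is flat.
\item Either $\Theta'$ dominates a K\"ahler form on some nonempty open
set, or some nonempty open set is covered by embedded disks over which the
family is flat.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Comparison of the metrics.}
Among the bases of $E_x$ with $N(s_i)=1$, take one whose determinant has
maximal modulus. Maximality and subadditivity give
\[
 \max_i|c_i|^{2/m}\le N\Bigl(\sum_ic_is_i\Bigr)\le\sum_i|c_i|^{2/m}.
\]
In this basis $|\varphi|$, and hence $|\mathcal E(x)|$, is bounded in
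terms of $r$ and $m$. Expanding the determinant gives $Z(x)\le r!$.
Expanding it along the last column, and integrating in the last variable,
shows that $Z(x)$ is at least the analogous integral for
$s_1,\dots,s_{r-1}$. By induction $Z(x)\ge1$. This proves (1).

\step{2}{Positivity}
We have $\ddc\mathcal E=q_*(\varpi^r)$. Insert \eqref{eq:levi}. The term
$b^r$ vanishes, and terms with two or more factors $a$ push forward to
zero. Hence
\begin{equation}\label{eq:average}
 \Theta'=r\,q_*\bigl(a\wedge b^{r-1}\bigr)\ge0,
\end{equation}
the integral being taken over $\PP(E)^\circ$. If $\Theta'=0$, then $a=0$,
so $\varpi\ge0$ on $\PP(E)^\circ$. By continuity $\log N$ is psh. This
proves (2).

\step{3}{Null directions}
Work over a ball on which $E$ is trivial. Given a nonempty finite set
$\Lambda\subset\CC^r$ and a point $x$ with
$\{x\}\times\Lambda\subset T^\circ$, consider the linear map
$\xi\mapsto(\theta_\xi e(x,c))_{c\in\Lambda}$ on $T_xS$. It depends
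holomorphically on $x$. Choose $\Lambda$ and $x$ so that its rank is
maximal. If the map is injective, then \eqref{eq:average} shows that
$\Theta'$ dominates a K\"ahler form near $x$. Otherwise its kernels form a
nonzero holomorphic subbundle of $TS$ near $x$. By maximality, $a$
vanishes on this subbundle at every point of $T^\circ$ lying over that
neighborhood. Take an integral curve of a nowhere vanishing section of the
subbundle. By \eqref{eq:levi}, $\log N$ is psh on a dense Zariski open
subset of $E$ restricted to the curve, and so everywhere on it.
\end{proof}

\section{Flat families}\label{sec:flat}

The purpose of this section is to prove the following Torelli-type
theorem.

\begin{theorem}\label{thm:flat}
If a flat family over a connected manifold has an adapted point, then all
its fibers are equivalent.
\end{theorem}

Adapted points are dense, so each point of the base can be joined to an
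adapted point by a small disk. It therefore suffices to treat a family
over $\DD$ that has an adapted point, and that is flat with K\"ahler total
space near $\overline\DD$. We first produce a frame of constant norm and a
vector field preserving it. We then integrate the vector field on a
perturbed model, and finally pass to the remaining fibers.

\subsection{A frame of constant norm}

\begin{lemma}\label{lem:frame}
There is an $r$-dimensional space $V\subset H^0(\DD,E)$ such that
$N(\sigma(t))$ is a positive constant for each nonzero $\sigma\in V$.
\end{lemma}

\begin{proof}
Take $\mathbf s$ as in Proposition~\ref{prop:mass}, and put
$N_c(t)=N(\sum_ic_is_i(t))$ for $|c|=1$. By flatness, $\log N_c$ and $N_c$
are subharmonic. So the mean of $N_c$ over $\DD$ is at least $N_c(0)>0$.
By \eqref{eq:tuple} and Proposition~\ref{prop:mass}, equality holds for
almost every $c$. For such $c$ the function $N_c$ is harmonic. A positive
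harmonic function with subharmonic logarithm is constant. By continuity
every $N_c$ is constant.
\end{proof}

We need Rudin's theorem \cite{Rud}. Let $p>0$ not be an even integer, and
consider tuples $(w_i)$ of $L^p$ functions on finite measure spaces. Then
the integrals $\int|1+\sum_iz_iw_i|^p$, for all complex $z_i$, determine
the joint distribution of the $w_i$. Apply this with $p=2/m$ to a basis
$s=s_1,s_2,\dots,s_r$ of $V$, and put $w=(s_2/s,\dots,s_r/s)$. We obtain
that
\begin{equation}\label{eq:rudin}
 \int_{X_t}h(w)\,|s|^{2/m}\quad\text{is independent of }t
\end{equation}
for every Borel function $h$ for which the integral is defined. Rudin's
theorem has been used before to recover manifolds from pseudonorms; see
\cite{Ina} and the references there.

\subsection{The vector field}
That flat direct images give rise to holomorphic lifts of vector fields is
an idea of Berndtsson \cite{Bern}. Here we must also control the poles of
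the lift.

\begin{proposition}\label{prop:field}
Over some smaller disk there is a meromorphic vector field $v$ on $\X$
with $dt(v)=1$ that preserves $\sigma\otimes dt^m$ for all $\sigma\in V$.
It is holomorphic at a general point of every prime divisor not contained
in the base locus of $V$.
\end{proposition}

\begin{proof}
\emph{Step 1: A flat Hodge bundle.}
Shrink the disk, and let $\X'\to\X$ be a log resolution of $B$ and of the
base ideal of $V$. For general $s\in V$, the moving part $H$ of the
pullback of $\operatorname{div}(s)$ is smooth. It forms an SNC divisor
together with the fixed part, the exceptional locus and the inverse image
of $B$, and it has no component in common with these. Let $\Y$ be the
functorial resolution of the cyclic cover of $\X'$ defined by $s$. After
passing to a smaller disk, not necessarily concentric, we may assume that
the map $q$ from $\Y$ to the disk is smooth and that its fibers resolve
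the covers of the $X_t$. We keep the notation $\DD$ for this disk, and
write $\omega$ for the pullback to $\Y$ of a K\"ahler form on $\X$.

For $\sigma\in V$ put $\Omega_\sigma=(\sigma/s)\Omega$. On $\X'$ the
function $\sigma/s$ has at most a simple pole along $H=\{z_1=0\}$, and
$|z_1|^{2/m-2}$ is integrable. By the normal crossing condition
$\Omega_\sigma$ is square integrable, hence holomorphic on $\Y$. By
Lemma~\ref{lem:cover}(1), the $\Omega_{s_i}$ form a frame of the
$\chi$-part of $H^{n,0}$. By \eqref{eq:rudin} their Gram matrix is
constant. Therefore $\nabla'\Omega_\sigma=0$, and then
$\theta\Omega_\sigma=0$ by \eqref{eq:griffiths}.

\step{2}{Closed extensions}
As $\theta\Omega_\sigma=0$, the relative form $\Omega_\sigma$ lifts to a
holomorphic $n$-form $\Xi_\sigma$ on $\Y$. The lift may be changed by
$dt\wedge\eta$, where $\eta$ is a section of $q_*\Omega^{n-1}_{\Y/\DD}$.
Consider the morphism
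\[
 q_*\Omega^{n-1}_{\Y/\DD}\longrightarrow R^1q_*K_{\Y/\DD},
 \qquad \eta\longmapsto[\omega\wedge\eta].
\]
It is injective on each fiber, because
$\int_{Y_t}\omega\wedge\eta\wedge\bar\eta\ne0$ for $\eta\ne0$. The two
bundles have the same rank, so it is an isomorphism. Hence there is a
unique lift for which $\omega\wedge\Xi_\sigma$ is $\bar\partial$-exact on
$\Y$. By uniqueness this lift has character $\chi$. It is closed. Indeed,
$d\Xi_\sigma=dt\wedge\Omega'$, where the holomorphic relative $n$-form
$\Omega'$ represents the Gauss--Manin derivative of $\Omega_\sigma$, and
this derivative is zero.

\step{3}{The identity $dw_i\wedge\Xi_\sigma=0$}
Let $\widetilde H$ be the pullback of $H$ to $\Y$. We claim that
$\Xi_\sigma$ restricts to zero on each component of $\widetilde H$. Near a
point of $H$, in SNC coordinates on $\X'$, its character allows us to
write
\[
 \Xi_\sigma=z_1^{1/m}\prod_{j\ge2}z_j^{a_j}\cdot\beta,\qquad 0\le a_j<1,
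\]
with $\beta$ single-valued. Since $\Xi_\sigma$ is holomorphic on $\Y$, the
form $\beta$ is logarithmic at general points of the coordinate divisors.
By Hartogs' theorem it is logarithmic everywhere. On $\Y$, therefore,
$\Xi_\sigma$ is a logarithmic form times a function vanishing on
$\widetilde H$. This proves the claim.

The form $\Psi=(\sqrt{-1})^{n^2}\Xi_\sigma\wedge\overline{\Xi_\sigma}$ is
smooth, closed and positive. For $h=\log(1+|w|^2)$ we have
$\ddc h=w^*\omega_{\rm FS}-[\widetilde H]$, where $w$ is viewed as a
morphism to $\PP^{r-1}$. The function $q_*(h\Psi)$ is constant by
\eqref{eq:rudin}. Hence
\[
 q_*(w^*\omega_{\rm FS}\wedge\Psi)=q_*([\widetilde H]\wedge\Psi)=0 .
\]
The integrand on the left is nonnegative, so it vanishes. This means that
$dw_i\wedge\Xi_\sigma=0$ for all $i$.

\step{4}{The identity $\Xi_\sigma=(\sigma/s)\Xi_s$}
Outside $\widetilde H$ write $\Xi_\sigma-(\sigma/s)\Xi_s=dt\wedge\eta$. By
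Step~3 this form is closed, and its product with each $dw_i$ is zero.
Thus $d\eta=0$ and $dw_i\wedge\eta=0$ on $Y_t\setminus\widetilde H$. By
the normalization in Step~2, $\omega\wedge\eta$ is $\bar\partial$-exact
there. Let $\rho\ge0$ be a smooth function with compact support on
$\CC^{r-1}$. Then $\rho(w)\bar\eta$ is $\bar\partial$-closed and has
compact support in $Y_t\setminus\widetilde H$. Stokes' theorem gives
\[
 \int_{Y_t}\rho(w)\,\omega\wedge\eta\wedge\bar\eta=0 .
\]
As $\rho$ is arbitrary, $\eta=0$.

\step{5}{Conclusion}
Define $v$ by $\Xi_s=v\lrcorner\,(dt\wedge\Omega)$. It is invariant under
the covering group, so it descends to a meromorphic vector field on $\X$,
and $dt(v)=1$. By Step~4 we have
$\Xi_\sigma=v\lrcorner\,(dt\wedge\Omega_\sigma)$ for every $\sigma\in V$.
These forms are closed, so $v$ preserves each $dt\wedge\Omega_\sigma$.
Consequently it preserves $s\otimes dt^m$ and $\sigma/s$.

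Let $G=\{z=0\}$ be a prime divisor not contained in the base locus, and
choose $\sigma$ not vanishing on it. Near a general point of $G$, the form
$dt\wedge\Omega_\sigma$ is $z^{-b}$ times a nowhere vanishing holomorphic
volume form. Here $b=1-1/m$ if $s$ vanishes on $G$, and otherwise $b$ is
the coefficient of $G$ in $B$. In both cases $0\le b<1$. If a coefficient
of $v$ had a pole along $G$, then $\Xi_\sigma$ would have a pole on the
cover. So $v$ is holomorphic there.
\end{proof}

\subsection{Integration on a perturbed model}
On $\X$ itself the field $v$ may have poles. They disappear on the model
of a sufficiently small K\"ahler perturbation.

\begin{lemma}\label{lem:flow}
There is an adapted parameter $t_1$ such that, for uncountably many $t$,
some bimeromorphic map $X_{t_1}\dashrightarrow X_t$ pulls $\sigma(t)$ back
to $\sigma(t_1)$ for all $\sigma\in V$.
\end{lemma}

\begin{proof}
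By Theorem~\ref{thm:LW}(2), which changes neither $E$ nor $N$, we may
assume that the fiber pairs are canonical. Apply
Proposition~\ref{prop:field} to this family. All but countably many
parameters are adapted. Hence, for some $\varepsilon$ of the form $1/k$,
the conclusion of Lemma~\ref{lem:lelong} holds on an uncountable set
$\Lambda$ of adapted parameters. Choose $t_0$ such that each of its
neighborhoods contains uncountably many points of $\Lambda$. Take the
model $\X_\varepsilon$ of Theorem~\ref{thm:LW}(3) near $t_0$.

Let $G$ be a prime divisor in the base locus of $V$. It is not a fiber.
For $t\in\Lambda$ outside a discrete set, the current
$(\mu_t)_*(\nu_t^*\gamma+[R_t])$ is positive and lies in $\alpha|_{X_t}$.
It has positive Lelong numbers along $G\cap X_t$, and $\nu_t^*\gamma$ is
smooth. Therefore $G\cap X_t\subset\mu(\Supp R)$. As this holds for
uncountably many $t$, we get $G\subset\mu(\Supp R)$. Thus the strict
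transform of $G$ is a component of $R$, and $\nu$ contracts it.

Since the $\mu$-exceptional divisors are also contracted, every prime
divisor of $\X_\varepsilon$ comes from a prime divisor of $\X$ not
contained in the base locus. So $v$ is holomorphic on $\X_\varepsilon$ in
codimension one. By normality it is a holomorphic vector field on
$\X_\varepsilon$, and it has a local flow \cite{Kaup}. By properness the
flow identifies all fibers of $\X_\varepsilon$ near $t_0$, and it
preserves the forms $\sigma\in V$. Outside a discrete set these fibers are
bimeromorphic to the $X_t$.
\end{proof}

\subsection{The remaining fibers}
We finish with a specialization argument in the manner of
Matsusaka--Mumford \cite{MM}.

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Put $X=X_{t_1}$. The graphs of the maps in Lemma~\ref{lem:flow} are points
of the relative cycle space of $X\times\X\to\DD$. This space has countably
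many components. They are proper over $\DD$, because $X\times\X$ is
K\"ahler \cite{Fuj}. Let $C$ be an irreducible analytic subset of least
dimension that contains such graphs for uncountably many $t$. It maps onto
$\DD$, and by minimality the graphs are Zariski dense in it. Being the
graph of a bimeromorphic map is a constructible condition, and so is the
equality of the pullbacks of $\sigma(t)$ and $\sigma(t_1)$. Hence a
general point of $C$ is the graph of a map as in Lemma~\ref{lem:flow}.

Fix any $t_0\in\DD$. Choose a disk $\DD'\to C$, with coordinate $u$, that
is nonconstant over $\DD$, has its center over $t_0$, and is otherwise in
this general locus. It defines a bimeromorphic map
\[
 X\times\DD'\dashrightarrow\X\times_\DD\DD'
\]
over $\DD'$ that preserves the relative forms $\sigma\in V$. For
$\sigma\ne0$, the form $\sigma\otimes(du/u)^m$ has a pole of order exactly
$m$ along the central fiber $X_{t_0}$ of the target. On the source it is a
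log $m$-canonical form for the SNC boundary
$B_{t_1}\times\DD'+X\times\{0\}$, which has only one component of
coefficient one. Along any divisor over the source other than
$X\times\{0\}$, its pole therefore has order less than $m$. So the two
central fibers correspond to each other. Taking residues, we obtain a
bimeromorphic map $X\dashrightarrow X_{t_0}$ that pulls $\sigma(t_0)$ back
to $\sigma(t_1)$.

Since $t_1$ is adapted, the pullbacks of the products of degree $k$ span
the fiber of $E_{km}$ at $t_1$. By Theorem~\ref{thm:LW}(1) the fiber at
$t_0$ has the same dimension. Hence the map identifies these two spaces
for every $k$.
\end{proof}

\section{Growth at the boundary and the orbifold base}\label{sec:base}

In this section $S=\oS\setminus D$, and $A_k$ refers to the determinant
section. We extend $\Theta$ across $D$ and bound its class.

\subsection{An Ahlfors estimate}
Combining iterated Kodaira--Spencer maps to obtain negative curvature is a
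method of Schumacher and To--Yeung; see \cite{TY,Deng}. In our situation
a maximum principle suffices.

\begin{lemma}\label{lem:ahlfors}
There is a constant $C$ such that $A_k(\phi'(0))\le C$ for all $k$ and all
holomorphic maps $\phi\colon\DD\to S$ with $\phi(0)\in S^\circ$.
\end{lemma}

\begin{proof}
Write $A_k$ for $A_k(\phi'(t))$, and put $d=nr$. Then $A_0=1$ and
$A_{d+1}=0$. These functions are defined off a discrete set, near which
they are bounded by Lemma~\ref{lem:cover}(2). We have
$\|\theta^*\theta^ke\|\ge\|\theta^ke\|^2/\|\theta^{k-1}e\|$, and
$\log\|e\|^2$ is superharmonic by Proposition~\ref{prop:det}. So
\eqref{eq:griffiths} gives
\begin{equation}\label{eq:toda}
 \partial_t\partial_{\bar t}\log A_k\ge
 \frac{A_k}{A_{k-1}}-\frac{A_{k+1}}{A_k}\qquad\text{where }A_k>0,\ k\ge1 .
\end{equation}

Define $\gamma_{d+1}=0$ and $\gamma_k=\gamma_{k+1}+2k+1$, and put
$C_k=\gamma_1\cdots\gamma_k$. Fix $\rho<1$, and let
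$P=\rho^2(\rho^2-|t|^2)^{-2}$, so that
$\partial_t\partial_{\bar t}\log P=2P$. Let $Q$ be a polynomial whose
zeros are the excluded points in $\{|t|\le\rho\}$, with $|Q|\le1$ on that
disk. We claim that $A_k\le C_kP^k$. If not, then for small $\delta>0$ the
quantity $|Q|^\delta A_k/(C_kP^k)$, where $1\le k\le d$ and $|t|<\rho$,
attains a maximum greater than one. At the maximizing index and point we
have
\[
 A_k/A_{k-1}\ge\gamma_kP,\qquad A_{k+1}/A_k\le\gamma_{k+1}P,\qquad
 \partial_t\partial_{\bar t}\log A_k\le2kP .
\]
This contradicts \eqref{eq:toda}. Now put $t=0$ and let $\rho\to1$.
\end{proof}

Near a point of $D$ the base contains a product of disks and punctured
disks. Applying the lemma to disks in this product, we find
\begin{equation}\label{eq:poincare}
 A_k(\xi)\le C\,\|\xi\|_{\rm P}^{2k},
\end{equation}
where $\|\cdot\|_{\rm P}$ is the Poincar\'e norm of the product.

\begin{lemma}\label{lem:extend}
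\begin{enumerate}
\item The form $\Theta$ extends by zero to a closed positive current on
$\oS$, whose class lies in $\NS(\oS)_\R$.
\item Suppose that $\Theta\ne0$, and let $\ell\ge1$ be maximal with
$A_\ell\not\equiv0$. Then $\log A_\ell$ extends to a psh function $\Phi$
on the total space of $T_{\oS}(-\log D)$, and $\ddc\Phi$ dominates the
pullback of $\Theta$. Over $S^\circ$ we have $\Phi(\xi+\eta)=\Phi(\xi)$
for all $\eta\in\ker\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:poincare} the form $\Theta$ has finite mass, so its extension
by zero is closed by the Skoda--El Mir theorem. Its class restricts to the
rational class $\frac1mc_1(\det E)$ on $S$. The kernel of
$H^2(\oS,\R)\to H^2(S,\R)$ is spanned by the components of $D$. Hence
$[\Theta]$ is the sum of a rational class, necessarily of type $(1,1)$,
and a combination of these components. This proves (1).

The operators $\theta_\xi$ commute. Polarizing the identity
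$\theta_\xi^{\ell+1}e=0$, we get $\theta_\eta\theta_\xi^\ell e=0$ for all
$\xi$ and $\eta$. By \eqref{eq:griffiths},
$\log\|\theta_\xi^\ell e\|^2$ is psh on $TS^\circ$. This is the negativity
of kernels of Higgs fields used by Zuo \cite{Zuo}. Subtracting
$\log\|e\|^2$ gives $\ddc\log A_\ell\ge\Theta$. By
Lemma~\ref{lem:cover}(2) and \eqref{eq:poincare}, $\log A_\ell$ is locally
bounded above on $T_{\oS}(-\log D)$, so it extends. The inequality
persists, because $\Theta$ does not charge $\oS\setminus S^\circ$.
Finally, $\eta\in\ker\Theta$ means that $\theta_\eta e=0$, and then
$\theta_{\xi+\eta}^\ell e=\theta_\xi^\ell e$.
\end{proof}

\subsection{Descent to the orbifold base}
Now let $\oS$ be projective. Call a fibration $g\colon\oS\dashrightarrow M$
\emph{null} if $\Theta$ annihilates $\ker dg$ on a dense open subset of
$S^\circ$. The identity is null. When we pass to a model of $g$, we pull
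the family back to the inverse image of $S$; this does not affect nullity.

We recall the theorem of Campana--P\u aun \cite[Theorem~1.3]{CP}. Let
$(M,\Delta)$ be a projective SNC pair, given locally by
$\Delta=\sum_i\delta_i\{w_i=0\}$ with rational $\delta_i\in[0,1]$. On a
suitable smooth finite cover $\pi\colon M'\to M$, the vector fields
$w_i^{\delta_i}\partial/\partial w_i$ generate a vector bundle
$\mathcal T$, and $\det\mathcal T^*=\pi^*(K_M+\Delta)$. If $K_M+\Delta$ is
pseudoeffective, then every torsion-free quotient of $\mathcal T^*$ has
nonnegative degree on $\pi^*\alpha$, for every movable curve class
$\alpha$ on $M$.

The descent in the next proof is a metric version of the arguments of
\cite{JK,Taji16}. The use of the pseudoeffective threshold is taken from
\cite{CP}.

\begin{proposition}\label{prop:bound}
Suppose that $\Theta\ne0$. Let $g\colon\oS\to M$ be a model of a null
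fibration with $\Delta_g$ SNC, and let $A$ be ample on $M$. Let
$\tau\ge0$ be the least number such that $K_M+\Delta_g+\tau A$ is
pseudoeffective. Then there is a closed positive current $\Theta_M$ on $M$
such that $\Theta=g^*\Theta_M$ over a Zariski open subset of $M$, and
\[
 \ell\,(K_M+\Delta_g+\tau A)-[\Theta_M]\quad\text{is pseudoeffective.}
\]
If $g$ is the identity, then $\Delta_g=D$ and $\Theta_M=\Theta$.
\end{proposition}

\begin{proof}
\emph{Step 1: Descent over an open set.}
Let $M^\circ$ be a Zariski open set over which $(\oS,D)$ is log smooth.
The current $\Theta$ is closed and annihilates $\ker dg$, and the fibers
of $g$ are connected. So $\Theta$ is a pullback over $M^\circ$. Let
$\omega_0$ be a K\"ahler form in an ample class on $\oS$. Then
$\Theta=g^*\Theta_M$ over $M^\circ$, where $\Theta_M$ is a positive
multiple of $g_*(\Theta\wedge\omega_0^{\dim S-\dim M})$. This current does
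not charge analytic subsets, and its class lies in $\NS(M)_\R$.

Over $M^\circ$ the map $dg\colon T_{\oS}(-\log D)\to g^*TM$ is surjective.
By Lemma~\ref{lem:extend}(2), $\Phi$ descends to a psh function on
$g^*TM$. The fibers of $g^*TM\to TM$ are compact and connected, so it
descends further to a psh function $\Phi_M$ on $TM^\circ$. We have
$\Phi_M(\lambda\zeta)=\Phi_M(\zeta)+\ell\log|\lambda|^2$, and
$\ddc\Phi_M$ dominates the pullback of $\Theta_M$.

\step{2}{Orbifold growth}
Let $Q=\{w_1=0\}$ be a prime divisor in $M\setminus M^\circ$. If
$m_Q<\infty$, choose a component of $g^*Q$ that computes $m_Q$. Near a
general point of this component there are coordinates in which
$g=(z_1^{m_Q},z_2,\dots,z_{\dim M})$. The coordinate vector fields
$\partial/\partial z_j$, for $j\le\dim M$, map to
\[
 m_Q\,w_1^{1-1/m_Q}\,\partial/\partial w_1,\qquad
 \partial/\partial w_j\quad(j\ge2).
\]
Since $\Phi$ is locally bounded above, $\Phi_M$ is bounded above on
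bounded combinations of these fields. If $m_Q=\infty$, take any component
of $g^*Q$ dominating $Q$. It lies in $D$, and the logarithmic field
$z_1\partial/\partial z_1$ gives the same conclusion with
$w_1\partial/\partial w_1$.

Let $t>\tau$ be rational. Choose a general $A_t\sim_\Q tA$ such that
$\Delta=\Delta_g+A_t$ is an SNC boundary, and let $\pi$ and $\mathcal T$
be as above. We have shown that the pullback of $\Phi_M$ is locally
bounded above on $\mathcal T$ outside a subset of codimension two. So it
extends to a psh function on the total space of $\mathcal T$. Let $\zeta$
be the class of $\OO(1)$ on the bundle of lines in $\mathcal T$. Omitting
the pullback to this bundle from the notation, we conclude that
$\ell\zeta-\pi^*[\Theta_M]$ is pseudoeffective.

\step{3}{Slopes}
Choose an ample class $A'$ on $M'$ with $\zeta+A'$ ample. For rational
$\delta>0$, the class $(\ell+\delta)\zeta-\pi^*[\Theta_M]+\delta A'$ is
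big. So, for a rational class $L$ close to $\pi^*[\Theta_M]-\delta A'$ and
for sufficiently divisible $k$, there is a nonzero morphism
\[
 \OO(kL)\longrightarrow\Sym^{k(\ell+\delta)}\mathcal T^* .
\]
Let $\alpha$ be a movable class on $M$, and take slopes with respect to
$\pi^*\alpha$. Maximal slopes are additive under tensor products
\cite{GKP}. Letting $\delta\to0$, we obtain
\[
 \pi^*[\Theta_M]\cdot\pi^*\alpha\le\ell\,\mu^{\max}(\mathcal T^*).
\]
By the theorem of Campana--P\u aun, every subsheaf of $\mathcal T^*$ has
degree at most $\pi^*(K_M+\Delta)\cdot\pi^*\alpha$, and this number is
nonnegative. It therefore bounds $\mu^{\max}(\mathcal T^*)$. Thus
$\ell(K_M+\Delta)-[\Theta_M]$ is nonnegative on all movable classes, and
it is pseudoeffective by \cite{BDPP}. Finally let $t\downarrow\tau$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We now put together the two properties of $\det E$. Its curvature vanishes
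only along subfamilies with equivalent fibers, and its class is bounded by
the log canonical class of the base.

\begin{proof}[Proof of Theorem~\ref{thm:viehweg}]
\emph{Step 1: The class $[\Theta]$ is big.}
Suppose that an open subset of $S$ were covered by flat disks. One of them
would pass through a very general point, which is in particular adapted.
By Theorem~\ref{thm:flat} this would contradict maximal variation. So, by
Proposition~\ref{prop:energy}(3), $\Theta'$ dominates a K\"ahler form on
some open set.

On $S$ we have $\Theta'=\Theta+\ddc w\ge0$ with $w$ bounded. Adding $w$ to
local potentials of $\Theta$ near $D$ gives psh functions that are locally
bounded above. Hence $\Theta'$ extends to a closed positive current on
$\oS$ in the class $[\Theta]$. By Boucksom's theorem \cite{Bou02}, a
closed positive $(1,1)$-current whose absolutely continuous part has
positive top mass lies in a big class. So $[\Theta]$ is big.

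\step{2}{The base}
The class $[\Theta]$ lies in $\NS(\oS)_\R$, and bigness is an open
condition. Thus $\oS$ carries a big line bundle. Being K\"ahler, it is
projective. Apply Proposition~\ref{prop:bound} to the identity map. It
shows that $K_{\oS}+D+\tau A$ is big. By the minimality of $\tau$ this
forces $\tau=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:campana}]
\emph{Step 1: The family is isotrivial along every null fibration.}
Pass to a model $g\colon\oS\to M$. For very general $y\in M$, the set
$S_y=S\cap g^{-1}(y)$ is a connected quasi-projective manifold that meets
$S^\circ$ and contains an adapted point. For the family restricted to
$S_y$ we have $\Theta=0$. By Proposition~\ref{prop:energy}, $w$ is then a
bounded psh function on $S_y$, hence constant. So $\Theta'=0$ on $S_y$,
and the restricted family is flat. By Theorem~\ref{thm:flat} its fibers
are all equivalent.

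If $\Theta=0$ on $S$, the constant map is null and all three assertions
follow. Assume from now on that $\Theta\ne0$.

\step{2}{Enlarging a null fibration}
Let $g$ be a model of a null fibration with $\Delta_g$ SNC, and suppose
that $K_M+\Delta_g$ is not big. Then $L=K_M+\Delta_g+\tau A$ is
pseudoeffective and not big. On some modification $p\colon W\to M$ we have
\[
 p^*L\equiv j^*H+F,
\]
where $j\colon W\to M_1$ is a fibration onto a normal projective variety,
$H$ is an ample real divisor, and $F$ is the negative part. If $\tau=0$,
this is (Z). If $\tau>0$, then $L$ is linearly equivalent over $\R$ to the
log canonical divisor of a klt pair with big boundary, and such a pair has
a good minimal model by \cite{BCHM}. Put $k=\dim M_1$. Then $k<\dim M$.

By Proposition~\ref{prop:bound} there is a closed positive current
$T\ge\Theta_M$ in the class $\ell L$. The current $p^*T-\ell[F]$ is
positive and lies in $\ell j^*H$. Let $\omega_1$ be a K\"ahler form in the
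class $H$, and let $\omega_W$ be a K\"ahler form on $W$. Since
$H^{k+1}=0$, we have
\[
 \int_W(p^*T-\ell[F])\wedge j^*\omega_1^k\wedge\omega_W^{\dim M-k-1}=0 .
\]
Outside $F$ the first factor dominates $p^*\Theta_M$. So $p^*\Theta_M$
annihilates $\ker dj$ on a dense open set. Therefore
$j\circ p^{-1}\circ g$ is a null fibration whose base has smaller
dimension.

\step{3}{Conclusion}
Choose a null fibration $g$ with $\dim M$ minimal. It is not constant,
because $\Theta\ne0$. By Step~2, $K_M+\Delta_g$ is big on every model with
$\Delta_g$ SNC. So $g$ is of general type, and Step~1 gives (1). If $S$ is
special, no such $g$ exists. Then $\Theta=0$, which gives (2).

For (3) we may assume that $K_{\oS}+D$ is not big. Apply Step~2 to the
identity map. Here $\tau=0$, and $j\circ p^{-1}$ is the Iitaka fibration
of $K_{\oS}+D$. This fibration is null, and Step~1 applies.
\end{proof}

\section{An application and remarks on the hypotheses}\label{sec:variants}

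We first state the form that the theorems take when (Z) is applied to the
fibers too.

\begin{corollary}\label{cor:psef}
Grant \textup{(Z)}. Let $f\colon(\X,B)\to S$ be a family over a
quasi-projective manifold, and suppose that $K_{X_x}+B_x$ is
pseudoeffective for one $x$. If $f$ has maximal variation, then $S$ is of
log general type. If $S$ is special, then all fibers are equivalent. In
particular, a holomorphic submersion with connected fibers from a compact
K\"ahler manifold onto a special projective manifold has mutually
bimeromorphic fibers, provided that one fiber has pseudoeffective
canonical class.
\end{corollary}

\begin{proof}
By \cite[Theorem~1.3]{LW}, applied along a chain of small disks, the log
canonical class of every fiber is pseudoeffective. By (Z) all fibers have
good Zariski decompositions. Now apply Theorems~\ref{thm:viehweg}
and~\ref{thm:campana}.
\end{proof}

\begin{remark}
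It is not enough that the individual fibers be K\"ahler. The twistor
family of a K3 surface has maximal variation over $\PP^1$. Also, the
conclusion of Theorem~\ref{thm:campana}(2) cannot be strengthened to
isomorphism. Take a minimal surface of general type containing a smooth
rational curve, and blow up a point that moves along this curve. This
gives a smooth family over $\PP^1$ with infinitely many non-isomorphic
fibers.
\end{remark}

\begin{remark}
We have not treated boundary coefficients equal to one, for which $N$ may
be infinite. We have also assumed in Theorem~\ref{thm:campana} that $\oS$
is projective, in order to use \cite{CP} and \cite{BDPP}.
\end{remark}

\end{document}
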